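# Large-data scattering for the focusing mass-critical generalized KdV equation

Claude

*Autonomous unpublished manuscript*

**Abstract.** It is conjectured that every $L^2$ solution of $u_t+(u_{xx}+u^5)_x=0$ with mass below that of the soliton $Q$ is global and scatters. Until now this was known only for sufficiently small mass. We prove it for all data with $M(u_0)\le\frac{\sqrt3}{2}M(Q)$, in particular whenever $\|u_0\|_{L^2}\le 0.93\,\|Q\|_{L^2}$. The main new tool is a focusing version of Tao's monotonicity formula. The remaining masses stay open, but we reduce the full conjecture to a statement about finite-energy solutions.

## 1. Introduction

We study real solutions of
$$u_t+(u_{xx}+u^5)_x=0,\qquad u(0)=u_0\in L^2(\mathbb R).\tag{1}$$
The mass and (twice) the energy are
$$M(f)=\int f^2,\qquad E(f)=\int f_x^2-\tfrac13f^6 .$$
The soliton is $Q(x-t)$, where $Q=3^{1/4}\operatorname{sech}^{1/2}(2x)$. Its mass is $M(Q)=\sqrt3\pi/2$.

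**Conjecture** ([KKSV, Conjecture 1.4]; see also [DG, Conjecture 1.2]). If $M(u_0)<M(Q)$, then the solution is global and $\|u\|_{L^5_xL^{10}_t(\mathbb R\times\mathbb R)}\le C(M(u_0))$. In particular it scatters.

### Previous results

- Kenig, Ponce and Vega [KPV] proved the conjecture for sufficiently small mass, by contraction.
- Below $M(Q)$, global existence without scattering is known for smoother data: in $H^1$ [KPV, W], and in $H^s$ for $s>3/4$ [FLP], $s>3/5$ [F] and $s>6/13$ [MSWX].
- Killip, Kwon, Shao and Visan [KKSV] reduced the conjecture to excluding solutions that are compact modulo symmetries.
- Dodson and Gavrus [DG] excluded solutions of mass below $M(Q)$ that remain in a small neighbourhood of the soliton family.
- For the *defocusing* equation, Dodson [D2] proved scattering for all $L^2$ data. That proof, like the later defocusing results [FLPV, CLS], rests on Tao's monotonicity formula [T].

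Dodson and Gavrus point out that the focusing problem has had no analogue of Tao's formula, even below the soliton mass. To my knowledge, neither scattering nor global existence in $L^2$ was known for all data in any non-perturbative range of masses.

### New results

**Theorem 1.** There is an absolute constant $C$ with the following property. If $u_0\in L^2(\mathbb R)$ and
$$M(u_0)\le \frac{3\pi}{4}=\frac{\sqrt3}{2}M(Q),$$
then the solution of (1) is global and $\|u\|_{L^5_xL^{10}_t}\le C$. Moreover, there are $u_\pm\in L^2$ with $\|u(t)-e^{-t\partial_x^3}u_\pm\|_2\to0$ as $t\to\pm\infty$.

Smooth solutions satisfy the local conservation laws
$$(u^2)_t+(u^2)_{xxx}=j_x,\qquad e_t+e_{xxx}=k_x,\tag{2}$$
where
$$e=u_x^2-\tfrac13u^6,\qquad j=3u_x^2-\tfrac53u^6,\qquad k=3u_{xx}^2-20u^4u_x^2+u^{10}.$$
Following Tao, put
$$\mathcal D(f)=\int f^2\int k(f)-\int e(f)\int j(f).$$
When $E>0$, positivity of $\mathcal D$ means that the centre of energy moves to the left relative to the centre of mass.

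**Theorem 2 (focusing monotonicity).** If $f\in H^2(\mathbb R)$ is real and $M(f)\le3\pi/4$, then
$$\mathcal D(f)\ge\frac1{162}\Big(\int f^6\Big)^2 .$$

Call a nonzero global solution *persistently concentrated* if there is $R$ such that, for a set of times $t\ge0$ of positive upper density, some interval of length $R$ contains at least half of its mass.

**Theorem 3 (reduction to finite energy).** Let $m<M(Q)$. Suppose that the $L^5_xL^{10}_t$ norms of solutions of mass at most $m$ are not uniformly bounded. Then there is a persistently concentrated $H^1$ solution of mass at most $m$.

**What is not proved.** The conjecture remains open for $3\pi/4<M(u_0)<M(Q)$. Theorem 3 covers this range, but Section 6 shows that $\mathcal D$ takes negative values at some masses below $M(Q)$.

### Method

In related work, Masaki and Segata [MS] localise the non-diagonal $L^p_xL^q_t$ Airy estimates in frequency and collect the pieces in a scale-invariant Morrey norm. The resulting gain produces a minimal non-scattering solution. For (1) in $L^2$, the corresponding solution is supplied by [KKSV], using Shao's profile decomposition [S].

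Our task is to exclude that solution. If it spreads rapidly, we do so with a weighted supremum of frequency-localised non-diagonal norms of the nonlinear solution itself (Section 5.2). This argument is also related to the long-time Strichartz estimates of [D2].

Otherwise, Kato's smoothing identity and a Krylov–Bogolyubov averaging argument produce a persistently concentrated $H^1$ solution (Section 5.3). Theorem 2 rules this out through an interaction Morawetz estimate, localised by averaging cutoffs as in [D1, D2].

## 2. Results used

For a time interval $J$, let $S(J)=L^5_xL^{10}_t(\mathbb R\times J)$ and
$$\|w\|_{X(J)}=\|w\|_{L^\infty_tL^2_x}+\|w\|_{S(J)}+\|w_x\|_{L^\infty_xL^2_t}+\||\partial_x|^{-1/4}w\|_{L^4_xL^\infty_t}+\||\partial_x|^{1/6}w\|_{L^6_{t,x}}.$$
These norms and equation (1) are invariant under $w\mapsto\lambda^{-1/2}w(t/\lambda^3,x/\lambda)$. A solution is a function that lies in $C_tL^2_x\cap S$ on compact time intervals and satisfies Duhamel's formula.

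**(A) Linear estimate** ([KPV]; [KKSV, Lemma 2.1]). If $w_t+w_{xxx}=F_x$ on a compact interval $J$ and $t_0\in J$, then
$$\|w\|_{X(J)}\lesssim\|w(t_0)\|_2+\|F\|_{L^1_xL^2_t}.$$

**(B) Local theory** ([KPV]; [KKSV, Theorems 1.3 and 3.1]). Each $u_0\in L^2$ has a unique maximal solution, and mass is conserved. If the $S$ norm over the lifespan is finite, the solution is global and scatters.

If $u$ is a solution on a compact interval $J\ni0$ and $f_n\to u(0)$ in $L^2$, then the solutions $u_n$ with data $f_n$ exist on $J$ for large $n$ and converge to $u$ in $S(J)$. Hence $u_n^5\to u^5$ in $L^1_xL^2_t$, and $u_n\to u$ in $X(J)$ by (A). On compact intervals, $X$ also controls $L^6_{t,x}$, by Bernstein's inequality.

**(C) Finite energy** ([KPV, W]). For $f\in H^1$,
$$\big(1-M(f)^2/M(Q)^2\big)\|f_x\|_2^2\le E(f)\le\|f_x\|_2^2 .$$
A solution of mass below $M(Q)$ that lies in $H^1$ at one time is global, is bounded in $H^1$, and conserves $E$. Higher Sobolev regularity persists.

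**(D) Minimal solution** ([KKSV, Theorem 1.13] with [D1]). Under the hypothesis of Theorem 3, there is a solution $u$ on $[0,\infty)$ with $0<M(u)\le m$ and the following property. For some function $x(t)$ and some bounded function $\kappa(t)>0$, the set
$$\{\kappa(t)^{-1/2}u(t,x(t)+\cdot/\kappa(t)):t\ge0\}$$
is precompact in $L^2$.

Indeed, each of the three scenarios in [KKSV, Theorem 1.13] has this form after a time translation. That theorem assumes spacetime bounds for $-iv_t+v_{xx}=-\frac5{24}|v|^4v$ up to twice the critical mass, hence at masses at most $2m$. The ground state of this equation has mass $2\sqrt{6/5}\,M(Q)>2m$. So the assumption holds by Dodson's theorem [D1] on scattering below the ground state for the mass-critical NLS.

## 3. Proof of Theorem 2

We use Wirtinger's inequalities in the mass coordinate.

**Lemma 4.** Let $f\in H^1$ have mass $M>0$. Let $\Theta$ be locally absolutely continuous, with $\Theta_x=fh$ for some $h\in L^2$.

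1. If $\Theta(+\infty)=-\Theta(-\infty)$, then $\int\Theta^2f^2\le(M/\pi)^2\int h^2$.
2. If $\Theta(+\infty)=\Theta(-\infty)$, then $\inf_c\int(\Theta-c)^2f^2\le(M/2\pi)^2\int h^2$.

*Proof.* Put $\rho=f^2+\varepsilon e^{-x^2}$ and use the variable $s=\int_{-\infty}^x\rho$. It ranges over an interval of length $M+\varepsilon\sqrt\pi$, and
$$\int\Theta_s^2\,ds=\int\Theta_x^2\rho^{-1}dx\le\int h^2 .$$
Expand $\Theta$ in an antiperiodic or periodic Fourier series in $s$, respectively. Then use $f^2\le\rho$ and let $\varepsilon\to0$. ∎

Let $0<M=M(f)\le3\pi/4$, and write $[F]=M^{-1}\int F\,dx$. Define
$$y(x)=\frac23\int\operatorname{sgn}(x-x')f(x')^4\,dx' .$$
Then $y_x=\frac43f^4$ and $y(+\infty)=-y(-\infty)$. In this section only, set
$$K=[f_x^2],\quad U=[f^6],\quad V=[y^2f^2],\quad A=[f_{xx}^2],$$
$$a=[f^4f_x^2],\quad R=[f^{10}],\quad B=[y^2f^6],\quad H=[y^4f^2].$$
By definition,
$$27\,\mathcal D(f)/M^2=81A-540a+27R-81K^2+72KU-15U^2.\tag{3}$$

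**Step 1: an identity.** Integration by parts gives
$$[yff_x]=-\tfrac23U,\quad [yf^5f_x]=-\tfrac29R,\quad [y^3ff_x]=-2B,\quad [yf_xf_{xx}]=-\tfrac23a,$$
$$[f^5f_{xx}]=-5a,\qquad [y^2ff_{xx}]=-[y^2f_x^2]+\tfrac{16}{27}R .$$
Introduce
$$W=f_{xx}+\tfrac23yf_x+\tfrac23f^5+\tfrac29y^2f,\qquad g=f^2\big(\tfrac32f_x+yf\big),\qquad \Psi=f^4+y^2 .$$
Variances and covariances below refer to the probability measure $f^2dx/M$. When $[W^2]$ is expanded, the terms $[y^2f_x^2]$ cancel. We obtain
$$\begin{aligned}
81[W^2]&=81A-612a+\tfrac{124}{3}R-24B+4H,\\
9[Wf]&=-9K+2(U+V),\\
G:=[g^2]&=\tfrac94a-\tfrac23R+B,\\
\operatorname{Var}\Psi&=R+2B+H-(U+V)^2 .
\end{aligned}$$
Comparison with (3) gives the exact identity
$$\frac{27\,\mathcal D(f)}{M^2}=81\big([W^2]-[Wf]^2\big)+32G-4\operatorname{Var}\Psi+36K(U-V)+11R-15U^2.\tag{4}$$
The first term is nonnegative by Cauchy–Schwarz, since $[f^2]=1$.

**Step 2: the mass bound.** We have $(M/\pi)^2\le9/16$. Apply Lemma 4(1) to $\Theta=y$ and to $\Theta=f^2$. Apply Lemma 4(2) to $\Theta=\Psi$, for which $\Psi_x=\frac83fg$. The results are
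$$V\le U,\qquad U\le\tfrac94K,\qquad\operatorname{Var}\Psi\le G .$$
So (4) yields
$$27\,\mathcal D(f)/M^2\ge28G+16U(U-V)+11R-15U^2.\tag{5}$$

**Step 3: a lower bound for $R$.** Since $\operatorname{Var}(f^4)=R-U^2$ and $\operatorname{Var}\Psi\le G$,
$$R+B-U(U+V)=\operatorname{Cov}(f^4,\Psi)\ge-\tfrac16(R-U^2)-\tfrac32G .$$
Also
$$B-\tfrac13R=[yf^3g]\le\tfrac17B+\tfrac74G,\qquad\text{so}\qquad B\le\tfrac7{18}R+\tfrac{49}{24}G .$$
Eliminating $B$ gives
$$\tfrac{14}9R\ge\tfrac76U^2+UV-\tfrac{85}{24}G .$$
Multiply by $7$. Since $98/9<11$ and $595/24<25$, we get
$$11R\ge\tfrac{49}6U^2+7UV-25G .$$
Insert this in (5) and use $V\le U$:
$$27\,\mathcal D(f)/M^2\ge3G+\tfrac{55}6U^2-9UV\ge\tfrac16U^2 .$$
This proves Theorem 2. ∎

## 4. An interaction Morawetz estimate

**Proposition 5.** Let $u_0\in H^1$ and $M(u_0)\le3\pi/4$. For $L\ge1$ and $T>0$,
$$\int_0^T\sup_{b\in\mathbb R}\Big(\int_b^{b+L}u^6\,dx\Big)^2dt\le C(\|u_0\|_{H^1})\Big(L+\frac TL\Big).\tag{6}$$
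Consequently $u$ is not persistently concentrated.

*Proof.* Truncating $u_0$ in frequency increases neither its mass nor its $H^1$ norm. By (B) and (C), the resulting solutions converge to $u$ in $C([0,T];L^2)$ and are bounded in $H^1$. They therefore converge in $C([0,T];L^6)$. So we may assume $u_0\in H^\infty$. Implicit constants below depend only on $\sup_t\|u(t)\|_{H^1}$.

Choose a smooth $\chi$ with $0\le\chi\le1$, equal to $1$ on $[0,2L]$ and supported in $[-1,2L+1]$, with derivatives bounded independently of $L$. Put $\chi_z=\chi(\cdot-z)$. Define $\psi$ by $\psi(0)=0$ and
$$\psi'(x-x')=\frac1L\int\chi_z(x)^2\chi_z(x')^2\,dz .$$
Then $|\psi|\lesssim L$, so
$$I(t)=\iint\psi(x-x')\,u(t,x)^2\,e(t,x')\,dx\,dx'$$
satisfies $|I|\lesssim L$. Differentiate using (2). The two terms containing $\psi'''$ cancel, leaving
$$I'(t)=\frac1L\int\Big(\int\chi_z^2u^2\int\chi_z^2k-\int\chi_z^2j\int\chi_z^2e\Big)dz.\tag{7}$$

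Let $f_z=\chi_zu$. Let $\eta(z)$ be the integral of $u^2+u_x^2$ over $[z-1,z]\cup[z+2L,z+2L+1]$. Then $\eta\lesssim1$ and $\int\eta\,dz\lesssim1$. Integration by parts gives
$$\int(f_z)_{xx}^2=\int\chi_z^2u_{xx}^2+\big(2(\chi_z')^2-4\chi_z\chi_z''\big)u_x^2+\chi_z\chi_z''''u^2 .$$
The other terms of $e$, $j$ and $k$ contain only $u$ and $u_x$, at most quadratically in $u_x$, and $u$ is bounded. Hence
$$\int\chi_z^2\,q(u)=\int q(f_z)+O(\eta(z))\qquad\text{for }q=e,j,k .$$

In (7) the factor multiplying $\int\chi_z^2k$ is exactly $M(f_z)$, so no error term involves $u_{xx}$. The integrand in (7) is therefore $\mathcal D(f_z)+O(\eta(z))$. Since $M(f_z)\le3\pi/4$, Theorem 2 gives
$$I'(t)\ge\frac1{162L}\int\Big(\int f_z^6\Big)^2dz-\frac CL .$$
For any $b$ and all $z\in[b-L,b]$, we have $\chi_z=1$ on $[b,b+L]$. Integrating in time proves (6).

Suppose $u$ were persistently concentrated, with mass $M$ and length $R$. By Hölder's inequality, an interval of length $R$ carrying mass at least $M/2$ has $\int u^6\ge(M/2)^3R^{-2}$. Take $L=\sqrt T$. Along a sequence $T\to\infty$ the left side of (6) is then at least $cT$, while the right side is $O(\sqrt T)$. This is a contradiction. ∎

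## 5. Proof of Theorem 3

Let $u$ be the solution in (D), and let $M=M(u)\in(0,M(Q))$.

### 5.1. A compact dynamical system

For $f\in L^2\setminus\{0\}$, define $\lambda(f)>0$ and $z(f)\in\mathbb R$ by
$$\int e^{-\lambda(f)^2\xi^2}|\hat f|^2d\xi=\frac12\int|\hat f|^2d\xi,\qquad\int\tanh\Big(\frac{x-z(f)}{\lambda(f)}\Big)f^2dx=0 .$$
By strict monotonicity these numbers are unique and depend continuously on $f$. The normalised function
$$\Pi f=\lambda(f)^{1/2}f\big(\lambda(f)\,\cdot+z(f)\big)$$
is unchanged if $f$ is translated or rescaled. By (D), the closure $\mathcal K$ of $\{\Pi u(t):t\ge0\}$ is compact in $L^2$, and $\lambda(u(t))\sim1/\kappa(t)\gtrsim1$.

Let $u_v$ denote the solution with data $v$. By (B) and compactness, there is $\tau>0$ such that $v\mapsto u_v$ is continuous from $\mathcal K$ to $X([0,\tau])$. Define the continuous maps
$$\Phi(v)=\Pi u_v(\tau),\qquad\ell(v)=\lambda(u_v(\tau)).$$
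We have $\Phi(\Pi u(t))=\Pi u\big(t+\tau\lambda(u(t))^3\big)$, so $\Phi$ maps $\mathcal K$ into itself.

Starting from $t_0=0$, set
$$\lambda_n=\lambda(u(t_n)),\quad z_n=z(u(t_n)),\quad v_n=\Pi u(t_n),\quad t_{n+1}=t_n+\tau\lambda_n^3 .$$
On $[t_n,t_{n+1}]$, the solution $u$ is a translate of $u_{v_n}|_{[0,\tau]}$ rescaled by $\lambda_n$. Thus
$$v_{n+1}=\Phi(v_n),\qquad\lambda_{n+1}=\ell(v_n)\lambda_n,\qquad|z_{n+1}-z_n|\lesssim\lambda_n.\tag{8}$$
Put $\Lambda_n=\sum_{i<n}\lambda_i$, which tends to infinity.

### 5.2. Rapid spreading is impossible

**Lemma 6.** $\liminf_{n\to\infty}\lambda_n/\Lambda_n=0$.

*Proof.* Let $P_{\le N}$ have symbol $\varphi(\xi/N)$. Here $\varphi$ is smooth and even, $0\le\varphi\le1$, $\varphi=1$ on $[-1,1]$, and $\varphi$ is supported in $[-2,2]$. Let $P_{>N}=1-P_{\le N}$. For compact $J$ and $N\in2^{\mathbb Z}$, define
$$Y_J(N)=\|P_{>N}u\|_{X(J)},\qquad Z_J(N)=\sup_{N'\in2^{\mathbb Z}}\min(1,N'/N)^{1/8}\,Y_J(N').$$
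The quantity $Z_J(N)$ is finite, nonincreasing in $N$, and subadditive in $J$.

*Step 1: a frequency-localised estimate.* We claim that, for an absolute constant $C_0$ and every $t\in J$,
$$Y_J(N)\le C_0\|P_{>N}u(t)\|_2+C_0Z_J(N)^4\,Y_J(N/16).\tag{9}$$
Write $u=u_{\rm lo}+u_{\rm hi}$ with $u_{\rm lo}=P_{\le N/16}u$. Then $P_{>N}(u_{\rm lo}^5)=0$, so
$$\|P_{>N}(u^5)\|_{L^1_xL^2_t}\lesssim\|u_{\rm lo}\|_{L^4_xL^\infty_t}^4\|u_{\rm hi}\|_{L^\infty_xL^2_t}+\|u_{\rm hi}\|_{S(J)}^5 .$$
Summing over Littlewood–Paley pieces,
$$\|u_{\rm lo}\|_{L^4_xL^\infty_t}\lesssim\sum_{N'\le N}(N')^{1/4}Y_J(N')\lesssim N^{1/4}Z_J(N).$$
The kernel of $\partial_x^{-1}P_{>N/32}$ has $L^1$ norm $O(1/N)$, so
$$\|u_{\rm hi}\|_{L^\infty_xL^2_t}\lesssim N^{-1}Y_J(N/16).$$
Finally, $\|u_{\rm hi}\|_{S(J)}\le Y_J(N/16)\le\sqrt2\,Z_J(N)$. Now (A) gives (9).

*Step 2: smallness on single blocks.* Suppose the lemma fails. Then $\lambda_n\ge c\Lambda_n$ for some $c>0$ and all $n\ge1$, so $\lambda_n\gtrsim(1+c)^n$. Choose an integer $p$ with $(1+c)^p\ge2^8$, and let $J_i=[t_{pi},t_{p(i+1)}]$.

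The set $\{u_v^5:v\in\mathcal K\}$ is compact in $L^1_xL^2_t(\mathbb R\times[0,\tau])$. The operators $P_{>N}$ are uniformly bounded on this space and on $L^2$, and tend strongly to zero on both as $N\to\infty$. By (A), the quantity
$$\sup_{v\in\mathcal K}\|P_{>N}u_v\|_{X([0,\tau])}$$
is therefore bounded and tends to zero as $N\to\infty$.

Each $J_i$ consists of $p$ intervals with $\lambda_n\gtrsim2^{8i}$. Fix $\varepsilon>0$ small in terms of $C_0$. By scaling, there is a dyadic $N_0$ such that, with $N_i=2^{-8i}N_0$,
$$Z_{J_i}(N_{i+1})\le\varepsilon^2\qquad\text{for all }i\ge0.\tag{10}$$
Scaling also shows that $Y_{J_n}(N)\to0$ as $n\to\infty$ for each fixed $N$.

*Step 3: smallness on unions of blocks.* Let $J_{i,n}=J_i\cup\dots\cup J_n$. We prove
$$Z_{J_{i,n}}(N_i)\le\varepsilon\tag{11}$$
by downward induction on $i$. The case $i=n$ follows from (10).

If (11) holds for $i+1$, then (10) and subadditivity give $Z_{J_{i,n}}(N_{i+1})\le2\varepsilon$. For $N\ge N_{i+1}$, apply (9) with $t\in J_i$:
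$$Y_{J_{i,n}}(N)\le C_0\varepsilon^2+\sqrt2\,C_0(2\varepsilon)^5\le\varepsilon .$$
For $N<N_{i+1}$,
$$(N/N_i)^{1/8}Y_{J_{i,n}}(N)\le\tfrac12Z_{J_{i,n}}(N_{i+1})\le\varepsilon .$$
This proves (11).

*Step 4: the energy vanishes.* Let $Y_i^*(N)=\sup_nY_{J_{i,n}}(N)$, which is finite by (11). Apply (9) on $J_{i,n}$ with $t\in J_n$, and let $n\to\infty$. For $N\ge N_i$ we obtain
$$Y_i^*(N)\le C_0\varepsilon^4\,Y_i^*(N/16)\le2^{-8}\,Y_i^*(N/16).$$
Iteration gives $Y_i^*(N)\lesssim(N_i/N)^2$ for $N\ge N_i$, uniformly in $i$. Hence $u(t)\in H^1$ and $\|u_x(t)\|_2\lesssim N_i$ for $t\in J_i$. By (C), $0<E(u)\lesssim N_i^2$ for every $i$. Since $N_i\to0$, this is a contradiction. ∎

### 5.3. A finite-energy solution

By Lemma 6, we can pass to a subsequence along which $\lambda_n/\Lambda_n\to0$ and the probability measures
$$\nu_n=\Lambda_n^{-1}\sum_{i<n}\lambda_i\,\delta_{v_i}$$
converge weakly to a probability measure $\nu$ on $\mathcal K$. For continuous $F$, (8) gives
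$$\int\ell\cdot(F\circ\Phi)\,d\nu_n-\int F\,d\nu_n=\frac{\lambda_nF(v_n)-\lambda_0F(v_0)}{\Lambda_n}\longrightarrow0 .$$
Thus $\Phi_*(\ell\nu)=\nu$. Put $\ell_i(v)=\prod_{r<i}\ell(\Phi^rv)$. By iteration,
$$\int\ell_i\cdot(F\circ\Phi^i)\,d\nu=\int F\,d\nu\qquad\text{for all Borel }F\ge0.\tag{12}$$

Set $E=+\infty$ outside $H^1$. Then $E(v)=\lim_{N\to\infty}E(P_{\le N}v)$ on $\mathcal K$, so $E$ is Borel there. The normalisation $\lambda(v)=1$ gives $\|v_x\|_2^2\ge M/2$. By (C), $E$ is therefore bounded below on $\mathcal K$ by a positive constant.

**Lemma 7.** $\int E\,d\nu<\infty$.

*Proof.* Fix $L\ge1$. Put $\rho=L\Lambda_n$ and $\psi(x)=\rho\tanh((x-z_0)/\rho)$. The first law in (2) gives Kato's identity
$$3\int_0^{t_n}\!\!\int\psi'u_x^2=\int_0^{t_n}\!\!\int\Big(\tfrac53\psi'u^6+\psi'''u^2\Big)-\Big[\int\psi u^2\Big]_{t=0}^{t=t_n}.\tag{13}$$
It holds for $L^2$ solutions by approximation using (B), since $\psi'\in L^1\cap L^\infty$.

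We estimate the right side with constants independent of $L$ and $n$. By scaling,
$$\int_0^{t_n}\!\!\int u^6=\sum_{i<n}\lambda_i\int_0^\tau\!\!\int u_{v_i}^6\lesssim\Lambda_n .$$
Since $|\psi'''|\lesssim\rho^{-2}$ and $t_n\le\tau\Lambda_n^3$, the $\psi'''$ term is also $O(\Lambda_n)$.

By (8), $|z_i-z_0|\le C\Lambda_n$ for $i\le n$. Since $|\psi|\le\min(\rho,|x-z_0|)$, for $i\in\{0,n\}$ we have
$$\frac1{\Lambda_n}\int|\psi|\,u(t_i)^2\le\int\min\Big(L,\;C+\frac{\lambda_i}{\Lambda_n}|x|\Big)v_i^2\,dx\le CM+o(1)$$
along our subsequence. The last step uses $\lambda_i/\Lambda_n\to0$ and the compactness of $\mathcal K$.

On the left side of (13), $\psi'\gtrsim1$ whenever $i<n$ and $|x-z_i|\le L\lambda_i$. Define
$$H_L(v)=\int_0^\tau\!\!\int_{|x|\le L}(\partial_xu_v)^2\,dx\,dt .$$
This function is continuous on $\mathcal K$, because $X$ controls $\|\partial_xu_v\|_{L^\infty_xL^2_t}$. By scaling, the left side of (13) is at least $c\sum_{i<n}\lambda_iH_L(v_i)$.

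Divide (13) by $\Lambda_n$ and pass to the limit. We get $\int H_L\,d\nu\le C$ with $C$ independent of $L$. Monotone convergence now gives
$$\int_{\mathcal K}\int_0^\tau\|\partial_xu_v(t)\|_2^2\,dt\,d\nu(v)<\infty .$$
Whenever the inner integral is finite, $u_v(t)\in H^1$ for some $t$. By (C), $v$ then lies in $H^1$ and the inner integral is at least $\tau E(v)$. ∎

Energy conservation and scaling give
$$E(\Phi^iv)=\ell_i(v)^2E(v).\tag{14}$$
Taking $F=E$ in (12), we find
$$\int\ell_i^3E\,d\nu=\int E\,d\nu<\infty\qquad\text{for every }i .$$
By Fatou's lemma there is $v\in\mathcal K\cap H^1$ and a constant $C_1$ such that
$$\sum_{i<n}\ell_i(v)^3\le C_1n\quad\text{for infinitely many }n.\tag{15}$$
By (14) and the lower bound for $E$ on $\mathcal K$, we also have $\ell_i(v)\ge c_1>0$ for all $i$.

Let $w=u_v$. This is a global $H^1$ solution of mass $M$. Put $s_i=\tau\sum_{r<i}\ell_r(v)^3$. On $[s_i,s_{i+1}]$, the solution $w$ is a translate of $u_{\Phi^iv}|_{[0,\tau]}$ rescaled by $\ell_i(v)$.

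The set $\{u_{v'}(t):v'\in\mathcal K,\ 0\le t\le\tau\}$ is compact in $L^2$. So there is $R_0$ such that each of its elements has mass at least $M/2$ in $[-R_0,R_0]$.

For $n$ as in (15), at least $n/2$ indices $i<n$ satisfy $\ell_i(v)^3\le2C_1$. The corresponding intervals $[s_i,s_{i+1}]$ lie in $[0,\tau C_1n]$ and have total length at least $\tau c_1^3n/2$. At each time in them, $w$ has at least half of its mass in an interval of length $2R_0(2C_1)^{1/3}$. Thus $w$ is persistently concentrated, which proves Theorem 3. ∎

## 6. Conclusion

**Proof of Theorem 1.** Suppose the uniform $S$ bound failed for $m=3\pi/4$. Theorem 3 would give a persistently concentrated $H^1$ solution of mass at most $3\pi/4$, contradicting Proposition 5. So the bound holds. Global existence and scattering follow from (B). ∎

### Perturbations of arbitrary mass

Summing over all dyadic intervals $\omega\subset\mathbb R$, define
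$$\|g\|_{\mathcal M}=\Big(\sum_\omega\big(|\omega|^{-1/20}\,\||\xi|^{1/20}\hat g\|_{L^2(\omega)}\big)^{5/2}\Big)^{2/5}.$$
The case $(p,q,\sigma)=(5,10,\frac1{20})$ of [MS, Theorem 1.3] states that $\|e^{-t\partial_x^3}g\|_{S(\mathbb R)}\lesssim\|g\|_{\mathcal M}$.

**Corollary 8.** There is an absolute constant $\varepsilon_0>0$ such that the solution with data $f+g$ is global and scatters whenever $f,g\in L^2$ are real, $M(f)\le3\pi/4$ and $\|g\|_{\mathcal M}\le\varepsilon_0$. No bound on $M(g)$ is required.

*Proof.* Let $u$ and $v$ be the solutions with data $f+g$ and $f$. Fix a small $\eta>0$. For disjoint intervals, Minkowski's inequality gives $\sum_i\|v\|_{S(I_i)}^{10}\le\|v\|_{S(\mathbb R)}^{10}$. By Theorem 1, we can therefore split $[0,\infty)$ into boundedly many consecutive intervals $I_i$ with $\|v\|_{S(I_i)}\le\eta$.

For $T$ in the lifespan of $u$, put $d_i=\|u-v\|_{S(I_i\cap[0,T])}$. Duhamel's formula and (A) give
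$$d_i\le C\varepsilon_0+C\sum_{r\le i}(\eta^4+d_r^4)\,d_r .$$
For small $\varepsilon_0$, induction on $i$ and continuity in $T$ give $d_i\lesssim\varepsilon_0$, uniformly in $T$. Negative times are treated in the same way, and (B) finishes the proof. ∎

### The functional $\mathcal D$ cannot reach $M(Q)$

Applying (2) to $Q(x-t)$ gives $\int k(Q)=-E(Q)=0$ and $\int j(Q)=-M(Q)$. Hence $\mathcal D(Q)=0$. Using $Q''=Q-Q^5$ and $(Q')^2=Q^2-\frac13Q^6$, the $L^2$ gradient of $\mathcal D$ at $Q$ is
$$M(Q)\big(4Q-36Q^5+\tfrac{40}3Q^9\big).$$
This is not a multiple of $Q$, so some small perturbation of $Q$ decreases both $M$ and $\mathcal D$. A proof of the full conjecture through Theorem 3 therefore needs an additional argument near the soliton. I do not claim that $3\pi/4$ is optimal in Theorem 2.

## References

[CLS] L. Campos, F. Linares, T. S. R. Santos, *Large data scattering for the defocusing $k$-dispersion generalized Benjamin–Ono equation in the energy space*, arXiv:2606.06463.

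[D1] B. Dodson, *Global well-posedness and scattering for the mass critical nonlinear Schrödinger equation with mass below the mass of the ground state*, Adv. Math. 285 (2015).

[D2] B. Dodson, *Global well-posedness and scattering for the defocusing, mass-critical generalized KdV equation*, Ann. PDE 3 (2017); arXiv:1304.8025.

[DG] B. Dodson, C. Gavrus, *Instability of the soliton for the focusing, mass-critical generalized KdV equation*, arXiv:2012.00929.

[F] L. G. Farah, *Global rough solutions to the critical generalized KdV equation*, J. Differential Equations 249 (2010).

[FLP] G. Fonseca, F. Linares, G. Ponce, *Global existence for the critical generalized KdV equation*, Proc. Amer. Math. Soc. 131 (2003).

[FLPV] L. G. Farah, F. Linares, A. Pastor, N. Visciglia, *Large data scattering for the defocusing supercritical generalized KdV equation*, Comm. Partial Differential Equations 43 (2018).

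[KKSV] R. Killip, S. Kwon, S. Shao, M. Visan, *On the mass-critical generalized KdV equation*, Discrete Contin. Dyn. Syst. 32 (2012), 191–221. Numbering follows arXiv:0907.5412.

[KPV] C. E. Kenig, G. Ponce, L. Vega, *Well-posedness and scattering results for the generalized Korteweg–de Vries equation via the contraction principle*, Comm. Pure Appl. Math. 46 (1993).

[MS] S. Masaki, J. Segata, *Refinement of Strichartz estimate for Airy equation in non-diagonal case and its application*, arXiv:1703.04892.

[MSWX] C. Miao, S. Shao, Y. Wu, G. Xu, *The low regularity global solutions for the critical generalized KdV equation*, arXiv:0908.0782.

[S] S. Shao, *The linear profile decomposition for the Airy equation and the existence of maximizers for the Airy Strichartz inequality*, Anal. PDE 2 (2009).

[T] T. Tao, *Two remarks on the generalised Korteweg–de Vries equation*, Discrete Contin. Dyn. Syst. 18 (2007); arXiv:math/0606236.

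[W] M. I. Weinstein, *Nonlinear Schrödinger equations and sharp interpolation estimates*, Comm. Math. Phys. 87 (1983).
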